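\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{Tr}\,}
\newcommand{\osc}{\mathop{\mathrm{osc}}}
\newcommand{\Mm}{\mathcal{M}^-}
\newcommand{\Mp}{\mathcal{M}^+}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Kr}{\mathcal{K}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\fp}{\mathrm{f.p.}\!\int}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{Calder\'on-Zygmund estimate and sharp Alexandroff-Bakelman-Pucci
exponent for degenerate fully non-linear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\footnotesize
\noindent\textsc{Abstract.} We consider viscosity solutions of
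$|Du|^\gamma F(D^2u)=f$, where $\gamma>0$ and $F$ is uniformly elliptic
and concave or convex. We show that $|Du|^\gamma Du$ is controlled in
$W^{1,q}_{loc}$ by the $L^q$ norm of $f$. This holds for all $q>n$ and,
when $\gamma\ge 2/n$, for all $q$ above Pucci's exponent. That threshold
is optimal if the ellipticity ratio is at least $n-1$. The main tool is
an Alexandroff-Bakelman-Pucci estimate, valid in the same range, which
uses the equation only at large gradients.
\end{quote}

\section{Introduction}

Caffarelli \cite{caff89} proved that if $F$ is uniformly elliptic and
concave, and if $f\in L^q$ with $q>n$, then solutions of $F(D^2u)=f$ have
second derivatives in $L^q_{loc}$. The present paper extends this
Calder\'on-Zygmund estimate to the degenerate equation
\begin{equation}\label{eq:main}
|Du|^\gamma F(D^2u)=f ,\qquad x\in B_1\subset\R^n ,
\end{equation}
where $n\ge2$ and $\gamma>0$. This is the non-divergence counterpart of
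the $p$-Laplace equation with $p=\gamma+2$. The function
$|x|^{(2+\gamma)/(1+\gamma)}$ solves \eqref{eq:main} with $F=\tr$ and a
constant $f$, and its Hessian is not in $L^q$ for large $q$. The quantity
that one can hope to control is therefore the derivative of
$$
V=|Du|^\gamma Du ,
$$
whose size is $|Du|^\gamma|D^2u|$. We address two questions. Does $DV$
inherit the integrability of $f$? How far below $n$ can the exponent go?
The second one is the analogue for \eqref{eq:main} of Pucci's problem
\cite{pucci}.

\paragraph{Known results.}
The viscosity theory of \eqref{eq:main} goes back to Birindelli and
Demengel \cite{bd}. An Alexandroff-Bakelman-Pucci (ABP) estimate with
$f\in L^n$ is due to D\'avila, Felmer and Quaas \cite{dfq} and to Imbert
\cite{imbert}, who needs ellipticity only for large gradients. Harnack's
inequality in that setting was proved in \cite{is16}. For bounded $f$,
solutions are $C^{1,\alpha}$ \cite{is13}, with $\alpha=1/(1+\gamma)$ when
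$F$ is concave \cite{art}.

Concerning second derivatives, the closest result we know of is that of
Byun, Kim and Oh \cite{bko}. They obtain an $L^\delta$ estimate of $DV$,
for a small $\delta>0$, when $f\in L^n$ and without concavity. For the
$p$-Laplace equation, Cianchi and Maz'ya \cite{cm} treat $q=2$ by means
of the divergence structure. We are not aware of an earlier estimate of
$DV$ in $L^q$ by $f$ in $L^q$ for \eqref{eq:main} with a general concave
$F$.

When $\gamma=0$, Fabes and Stroock \cite{fs} and Escauriaza \cite{esc}
reached exponents slightly below $n$. Pucci's conjecture on the best
exponent in the ABP estimate was proved in the plane in \cite{aim} and for
integer exponents in \cite{kt}. It has just been settled by Chen,
Trudinger and Wang \cite{ctw}, who also obtain sharp exponents when
ellipticity is measured with the largest eigenvalue; see also
\cite{hw,mty}. These results concern uniformly elliptic operators.

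\paragraph{Main results.}
We fix $0<\lambda\le\Lambda$ and denote by $\mathcal M^\pm$ the
corresponding Pucci operators.

\paragraph{Assumption (A).}
\begin{itemize}
\item $F(0)=0$ and $\Mm(X-Y)\le F(X)-F(Y)\le\Mp(X-Y)$ for all symmetric
matrices $X,Y$;
\item $F$ is concave or convex.
\end{itemize}
Let $q_P\in[n/2,n)$ be Pucci's exponent, given explicitly in
\eqref{eq:qP}. It equals $n\Lambda/(\Lambda+(n-1)\lambda)$ when
$\Lambda\ge(n-1)^2\lambda$, in particular when $n=2$. We set
$$
q_\gamma=\min\big\{n,\ \max(q_P,1/\gamma)\big\}.
$$
Thus $q_\gamma=q_P$ whenever $\gamma\ge1/q_P$, for instance when
$\gamma\ge2/n$.

Theorem~\ref{thm:abp} is an ABP estimate with $f\in L^s$, for every
$s>q_\gamma$. Theorem~\ref{thm:cz} is the Calder\'on-Zygmund estimate
$$
\big\||Du|^\gamma Du\big\|_{W^{1,q}(B_{1/2})}\le
C\big(\|u\|_{L^\infty(B_1)}^{1+\gamma}+\|f\|_{L^q(B_1)}\big),
\qquad q_\gamma<q<\infty .
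$$
Proposition~\ref{prop:sharp} shows that neither range can be extended when
$\gamma\ge1/q_P$ and $\Lambda\ge(n-1)\lambda$. For the remaining values of
the parameters, we do not know whether $q_\gamma$ is the best threshold.

\paragraph{Additional comments.}
We start from the idea of \cite{imbert}. The proof of the ABP estimate
uses the equation only where the solution meets an envelope, and small
slopes can be left out of the area formula. For $f\in L^n$ this
restriction is free, because one integrates the Jacobian of the gradient
map itself. Below $n$ one has to combine the Jacobians of a whole family
of maps, and small slopes can no longer be cut off directly.

We build the restriction into the envelope instead, by requiring it to
increase in a fixed direction. This creates a new region, where the
constraint is active and the Hessian is not controlled. We eliminate it
with a weight that vanishes there. The weight appears when paraboloids are
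slid horizontally and their contact points are counted according to their
Morse index (Lemma~\ref{lem:morse}). It grows linearly in the gradient,
which explains the condition $\gamma s\ge1$.

Several ingredients are borrowed. Determinants restricted to a given index
were introduced by \v Sver\'ak \cite{sverak}, and Guerra \cite{guerra}
derived sharp integral inequalities from Morse theory. For fractional
elementary symmetric functions, see \cite{mty}. We claim no novelty for
the value of $q_P$ or for the unweighted form of Lemma~\ref{lem:int};
compare \cite{ctw}. We prove all we need in this direction and do not rely
on these preprints. The use of the sharp maximal function for degenerate
equations goes back to Iwaniec \cite{iw}.

\paragraph{Organization of the article.}
Section~\ref{sec:prelim} collects the results that we quote and defines
$q_P$. The ABP estimate is proved in Section~\ref{sec:abp}. The
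Calder\'on-Zygmund estimate is stated in Section~\ref{sec:cz}, and its
optimality is the subject of Section~\ref{sec:sharp}. Its proof occupies
Section~\ref{sec:proofs}. Two preliminary lemmata are proved in
Appendix~\ref{app}.

\paragraph{Notation.}
We write $w_1$ for $\partial w/\partial x_1$. The mean of $g$ on a set $B$
is $(g)_B$. We put $[g]_{s,B}=(|g|^s)_B^{1/s}$ and
$M_sg(x)=\sup_r[g]_{s,B_r(x)}$. The eigenvalues of a symmetric matrix are
$\kappa_1\ge\dots\ge\kappa_n$, and $\sigma_j$ is their $j$-th elementary
symmetric function. The set of subjets of $u$ at $x$ is $D^{2,-}u(x)$. A
constant is universal if it depends only on $n,\lambda,\Lambda,\gamma$ and
the exponents $s,q$.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Pucci operators.}
Our sign convention is opposite to that of \cite{imbert}. We set
$\Mp(X)=-\Mm(-X)$ and
\begin{equation}\label{eq:pucci}
\Mm(X)=\inf_{\lambda I\le a\le\Lambda I}\tr(aX)
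=\min_{0\le j\le n}\Big(\lambda\sum_{i\le n-j}\kappa_i
+\Lambda\sum_{i>n-j}\kappa_i\Big).
\end{equation}
Throughout, $f$ is continuous. A solution of \eqref{eq:main} is a
continuous function such that $|p|^\gamma F(X)\le f(x)$ for
$(p,X)\in D^{2,-}u(x)$, with the reverse inequality for superjets.

\paragraph{Regularity results.}
Under Assumption~(A), the following facts are known for viscosity
solutions.
\begin{itemize}
\item[(R1)] If $F(D^2h)=0$ in $B_4$, then
$\|h\|_{C^{2,\alpha}(B_2)}\le C\|h\|_{L^1(B_4)}$ with $C$ and $\alpha>0$
universal \cite[Theorems~4.8 and~6.6]{cc}.
\item[(R2)] If $F(D^2u)=g$ in $B_2$, $g$ is continuous and $n<r<\infty$,
then $\|D^2u\|_{L^r(B_1)}\le C_r(\|u\|_{L^\infty(B_2)}+\|g\|_{L^r(B_2)})$
and the equation holds a.e.\ \cite[Theorem~7.1]{cc}.
\item[(R3)] If $p\in\R^n$ and $|p+Dh|^\gamma F(D^2h)=0$, then $F(D^2h)=0$
\cite[Lemma~6]{is13}.
\item[(R4)] Solutions of \eqref{eq:main} with locally bounded $f$ are
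locally $C^{1,1/(1+\gamma)}$ \cite[Corollary~3.2]{art}.
\end{itemize}
The map $\Phi(p)=|p|^\gamma p$ satisfies, up to universal factors,
\begin{equation}\label{eq:Phi}
|\Phi(p)-\Phi(p')|\simeq(|p|+|p'|)^\gamma|p-p'|,\qquad
|D\Phi(p)X|\simeq|p|^\gamma|X| .
\end{equation}
The next lemma ensures that the norms we estimate are finite.

\begin{lem}\label{lem:qual}
Assume {\rm(A)} and let $u$ solve \eqref{eq:main}. For all $r<\infty$,
$V=\Phi(Du)$ belongs to $W^{1,r}_{loc}$. In the open set $\{Du\ne0\}$,
$u$ is $W^{2,r}_{loc}$, the equation holds a.e.\ and $DV=D\Phi(Du)D^2u$.
On $\{Du=0\}$, $DV=0$ a.e.
\end{lem}

\paragraph{Pucci's exponent.}
For $0<\theta<1$ and $0\le j\le n$, consider the Krawtchouk polynomials
$$
\Kr_j(q;\theta)=\sum_{i=0}^j\binom ji\binom qi\binom ni^{-1}(-\theta)^{-i}.
$$
They are orthogonal for a binomial law on $\{0,\dots,n\}$. For $i<n$ they
satisfy \cite[\S9.11]{kls}
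\begin{equation}\label{eq:rec}
\theta(n-i)(\Kr_{i+1}-\Kr_i)+(1-\theta)\,i\,(\Kr_{i-1}-\Kr_i)=-q\,\Kr_i .
\end{equation}
Let $z_j(\theta)$ be the smallest zero of $\Kr_j$. Since zeros interlace
and $\Kr_j(0;\theta)=1$, we have $n\theta=z_1>z_2>\cdots$ and
\begin{equation}\label{eq:sturm}
q<z_j(\theta)\iff \Kr_i(q;\theta)>0\ \text{ for all } i\le j .
\end{equation}
We define
\begin{equation}\label{eq:qP}
\theta_j=\frac{j\Lambda}{j\Lambda+(n-j)\lambda},\qquad
q_j=z_j(\theta_j),\qquad q_P=\max\Big(\frac n2,q_1,\dots,q_{n-1}\Big).
\end{equation}
The two zeros of $\Kr_2$ lie in $(0,n)$ and are separated by an integer,
so $q_j<n-1$ for $j\ge2$. Hence $q_P=q_1=n\theta_1$ when
$\Lambda\ge(n-1)^2\lambda$.

\paragraph{A function of the Hessian.}
Let $s\in(1,n)$ not be an integer and let $k=\lfloor s\rfloor$. The
G\aa rding cone $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$ is convex, both
in $\R^n$ and in the space of symmetric matrices. Its closure is
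$\{\sigma_1,\dots,\sigma_k\ge0\}$, and $\sigma_k=0$ on its boundary.
Deleting one entry maps $\Gamma_k$ into $\Gamma_{k-1}$, so
$\kappa_k+\dots+\kappa_n\ge0$ on $\overline\Gamma_k$. See \cite{wang} for
these facts. For $t>0$, put
$$
\B(X;t)=\sum_{j=0}^n(-1)^{k-j}\sigma_j(X)\frac{t^{s-j}}{s-j},
$$
so that
\begin{equation}\label{eq:dB}
\partial_t\B(X;t)=(-1)^{n-k}\,t^{s-n-1}\det(X-tI).
\end{equation}
On $\overline\Gamma_k$ we define $\B(X)=\B(X;\kappa_k)$ if $\kappa_k>0$,
and $\B(X)=0$ otherwise. This function is homogeneous of degree $s$. Let
$\Oo=\{X\in\Gamma_k:\B(X)>0\}$, and let $\Cc\subset\overline\Gamma_k$ be
the closed convex hull of $\Oo$.

\begin{lem}\label{lem:cone}
\begin{itemize}
\item[\rm(a)] $\B$ is continuous on $\overline\Gamma_k$, non-positive on
$\partial\Gamma_k$ and positive on positive definite matrices.
\item[\rm(b)] Every $X\in\Cc$ satisfies
$\kappa_n\ge-\frac{n-s}{n(s-1)}\tr X$. In particular $|X|\le C\,\tr X$.
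\item[\rm(c)] If $s>q_P$, then $\Mm(X)\ge c|X|$ on $\Cc$, with $c>0$
universal.
\end{itemize}
\end{lem}

\paragraph{Rescaling solutions.}
If $u$ solves \eqref{eq:main}, then $u(x_0+rx)/N$ solves an equation of
the same form, with the operator $r^2N^{-1}F(Nr^{-2}X)$, which still
satisfies (A). Both $f$ and $DV$ are multiplied by
$r^{2+\gamma}N^{-1-\gamma}$, and $V$ by $r^{1+\gamma}N^{-1-\gamma}$.

\section{An ABP estimate}\label{sec:abp}

Our first result bounds the distance by which a super-solution can fall
below an affine function. The equation is used only at gradients which are
at least half as large as the slope of that function.

\begin{thm}[ABP estimate]\label{thm:abp}
Let $s>q_\gamma$ and $p_0\in\R^n\setminus\{0\}$. Let
$u,f\in C(\overline B_d)$, with $f\ge0$, be such that for $x\in B_d$
\begin{equation}\label{eq:large}
\left.\begin{array}{r}(p,X)\in D^{2,-}u(x)\\ |p|\ge|p_0|/2\end{array}\right\}
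\Rightarrow |p|^\gamma\Mm(X)\le f(x).
\end{equation}
If $u\ge p_0\cdot x$ on $\partial B_d$, then
\begin{equation}\label{eq:abp}
\min\Big\{\sup_{B_d}(p_0\cdot x-u),\ |p_0|d\Big\}
\le C_0|p_0|^{-\gamma}d^{2-n/s}\|f\|_{L^s(B_d)}
\end{equation}
with $C_0$ universal.
\end{thm}

\begin{cor}\label{cor:abp}
Let $s>q_\gamma$, $M\ge0$ and $u,f\in C(\overline B_d)$ with $f\ge0$.
Suppose that $|p|^\gamma\Mm(X)\le f(x)$ for all $(p,X)\in D^{2,-}u(x)$
with $|p|\ge M$. Then
$$
\sup_{B_d}u^-\le\sup_{\partial B_d}u^-
+Cd\Big(M+\big(d^{1-n/s}\|f\|_{L^s(B_d)}\big)^{\frac1{1+\gamma}}\Big).
$$
\end{cor}

\begin{proof}
Take $|p_0|\ge2M$ with $|p_0|^{1+\gamma}>C_0d^{1-n/s}\|f\|_{L^s}$. The
right-hand side of \eqref{eq:abp} is then less than $|p_0|d$. Applying the
theorem to $u+\sup_{\partial B_d}u^-+|p_0|d$ gives
$u\ge-\sup_{\partial B_d}u^--3|p_0|d$.
\end{proof}

The proof of the theorem rests on two lemmata, in which $s$, $k$ and $\B$
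are as in Section~\ref{sec:prelim}. We set
$\Dd(A)=(-1)^{n-k}\det A$ if $\kappa_k(A)>0$, and $\Dd(A)=0$ otherwise.

\begin{lem}[Weighted Morse inequality]\label{lem:morse}
Let $w\in C^\infty(\R^n)$ have a bounded gradient. Assume that
$\inf w_1>0$ and that $D^2w\to0$ at infinity. Then for every $t>0$,
$$
\int_{\R^n}w_1\,\Dd(D^2w-tI)\ge0 .
$$
\end{lem}

\begin{proof}
The integrand has bounded support. Write $y=(y_1,y')$ and consider
$$
\Xi(y)=\Big(y'-\frac{D_{y'}w(y)}t,\ w(y)-\frac{|Dw(y)|^2}{2t}\Big).
$$
The matrix $D\Xi$ is the product of the matrix with rows
$e_2,\dots,e_n,Dw$ and of $I-D^2w/t$. Thus
$|\det D\Xi|=t^{-n}w_1|\det(D^2w-tI)|$. Let $N_i(\zeta)$ be the number of
points of $\Xi^{-1}(\zeta)$ at which $D^2w-tI$ has exactly $i$ positive
eigenvalues. By the area formula, the integral equals
$$
t^n\int_{\R^n}\sum_{i\ge k}(-1)^{i-k}N_i(\zeta)\,d\zeta .
$$
By Sard's theorem, it is enough to show that the sum is non-negative at
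each regular value $\zeta=(z',c)$.

Put $z=(0,z')$ and define a smooth function $Y$ on $\R^n$ by
$$
w\big(x+Y(x)e_1\big)=c+\tfrac t2|x-z|^2 .
$$
This is possible because $\inf w_1>0$. Since $w$ is Lipschitz,
$Y\to+\infty$ at infinity. With $y=x+Y(x)e_1$, the point $x$ is critical
for $Y$ if and only if $Dw(y)=t(x-z)$. Hence $x\mapsto y$ is a bijection
from the critical points of $Y$ onto $\Xi^{-1}(\zeta)$, with inverse
$y\mapsto z+Dw(y)/t$. The critical points form a bounded set, and at each
of them
$$
w_1(y)D^2Y(x)=tI-D^2w(y).
$$
So $Y$ is a proper Morse function, bounded below, with finitely many
critical points, of which $N_i$ have index $i$. As $\R^n$ is contractible,
the Morse inequalities \cite[\S5]{milnor} give
$$
\sum_{i=0}^n(-1)^iN_i=1,\qquad
\sum_{i<k}(-1)^{k-1-i}N_i\ge(-1)^{k-1}.
$$
Multiplying the identity by $(-1)^k$ and adding the inequality, we obtain
$\sum_{i\ge k}(-1)^{i-k}N_i\ge0$.
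\end{proof}

\begin{lem}\label{lem:int}
Let $\eps,R>0$, $L>2\eps R$ and $P=Lx_1+\frac\eps2|x|^2+\mathrm{const}$.
Let $w\in C^{1,1}(\overline B_R)$ coincide with $P$ near $\partial B_R$.
If $w_1\ge0$ and $D^2w\in\overline\Gamma_k$ a.e., then
$$
\int_{B_R}w_1\,\B(D^2w)\ge\int_{B_R}P_1\,\B(\eps I).
$$
\end{lem}

\begin{proof}
We mollify $w$ and $P$, and add $\tau(\frac12|x|^2+2Rx_1)$ to both, with
$\tau>0$ small. Since $\overline\Gamma_k$ is convex and $\B$ is
continuous, dominated convergence allows us to assume that $w$ is smooth,
that $w_1>0$ and $\kappa_k(D^2w)\ge\tau$ on $\overline B_R$, and that
$\eps\ge\tau$.

Choose a smooth concave non-decreasing function $\chi\le2\eps R$ with
$\chi(r)=\eps r$ on $[0,R]$. Extend $P$ to $\R^n$ as
$Lx_1+\int_0^{|x|}\chi+\mathrm{const}$, and let $w=P$ outside $B_R$. The
eigenvalues of $D^2P$ are $\chi(r)/r$, with multiplicity $n-1\ge k$, and
$\chi'(r)\le\chi(r)/r$. Hence $\{\kappa_k(D^2P)>t\}$ is either empty or a
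ball $B_\rho$ with $\chi(\rho)=t\rho$. In the second case
$$
\int_{B_\rho}P_1\det(D^2P-tI)=L\,|B_1|\,(\chi(\rho)-t\rho)^n=0,
$$
because $P_1-L$ is odd and the determinant is radial. In both cases
$\int_{\R^n}P_1\Dd(D^2P-tI)=0$. Lemma~\ref{lem:morse} therefore gives
$$
\int_{B_R}w_1\Dd(D^2w-tI)\ge\int_{B_R}P_1\Dd(\eps I-tI),\qquad t>0 .
$$
We multiply by $t^{s-n-1}$ and integrate over $t>\tau$. By \eqref{eq:dB},
$$
\int_{B_R}w_1\big(\B(D^2w)-\B(D^2w;\tau)\big)\ge
\int_{B_R}P_1\big(\B(\eps I)-\B(\eps I;\tau)\big).
$$
It remains to see that the terms containing $\tau$ cancel. This holds
because $\int w_1\sigma_j(D^2w)$ is unchanged by compactly supported
variations. Indeed, the matrix
$T^{ab}=(\partial\sigma_j/\partial X_{ab})(D^2w)$ is divergence free, so
the first variation in the direction $\varphi$ is
$$
\int\varphi_1\sigma_j+w_1T^{ab}\varphi_{ab}
=\int\varphi\,\big(-\partial_1\sigma_j+T^{ab}w_{1ab}\big)=0. \qedhere
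$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abp}]
\emph{Step 1: reductions.} By scaling and rotation, we take $d=1$ and
$p_0=2e_1$. The function $v=u-x_1$ satisfies $v\ge x_1$ on $\partial B_1$
and
\begin{equation}\label{eq:jets}
(\xi,X)\in D^{2,-}v(x),\ \ \xi_1\ge0\quad\Rightarrow\quad
(1+\xi_1)^\gamma\Mm(X)\le f(x).
\end{equation}
Let $m=\max(x_1-v)$, attained at $x_0$. We may assume that $m>0$ and,
after adding a non-negative constant to $v$, that $m\le1/5$. We have to
prove that $m\le C\|f\|_{L^s}$.

Let $v^\delta(x)=\min_{y\in\overline B_1}(v(y)+|x-y|^2/(2\delta))$. This
function is semi-concave, lies below $v$ and tends to $v$ uniformly. On
any compact subset of $B_1$, it satisfies \eqref{eq:jets} for small
$\delta$, with a right-hand side $f^\delta$ which tends to $f$ uniformly.
We take $\delta$ so small that $v^\delta>x_1-m/4$ near $\partial B_1$ and
$v^\delta\ge x_1-5m/4$ in $B_1$. All the contact points used below lie in
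a compact subset of $B_1$ independent of $\delta$.

If $s\ge n$, we argue as in \cite{imbert}. Each slope in $B_{m/4}$ is
attained at an interior lower contact point of $v^\delta-x_1$. There
\eqref{eq:jets} applies, so that $0\le D^2v^\delta\le\lambda^{-1}f^\delta I$
a.e.\ on the set of such points. The area formula gives
$m\le C\|f^\delta\|_{L^n}$, which is enough.

From now on $s<n$, so $s>q_P\ge n/2$ and $\gamma s>1$. By H\"older's
inequality, we may decrease $s$ slightly and assume that it is not an
integer.

\smallskip\emph{Step 2: admissible functions.} The cone $\Cc$ contains the
non-negative matrices and lies in $\{\tr X\ge0\}$. It is thus an
intersection of half-spaces $\{\tr(aX)\ge0\}$ with $a$ positive definite.
We call a continuous function \emph{admissible} if it is subharmonic for
all the corresponding operators $\tr(aD^2)$. Admissibility is preserved by
maxima, averages and uniform limits. A $C^2$ function touching an
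admissible one from above has its Hessian in $\Cc$ at the contact point.

Fix $0<\beta<2-n/s$. The eigenvalues of $D^2|x|^\beta$ are proportional to
$(1,\dots,1,\beta-1)$, which violates Lemma~\ref{lem:cone}(b). By
comparison in a punctured ball, every admissible function $z$ satisfies
\begin{equation}\label{eq:holder}
z(x)-z(y)\le|x-y|^\beta\sup_{B_1(y)}(z-z(y)),\qquad |x-y|\le1 .
\end{equation}

\smallskip\emph{Step 3: the increasing envelope.} Let
$P=x_1-\frac m2+\frac m4|x|^2$. Let $\varphi=\min(P,v^\delta)$ in $B_1$
and $\varphi=P$ elsewhere. This function is semi-concave, since
$v^\delta>P$ near $\partial B_1$. Set
$$
\underline w=x_1-\tfrac m2+\tfrac m2\big(3|x|-\tfrac92\big)\ \text{ in }B_3,
\qquad \underline w=P\ \text{ elsewhere}.
$$
Then $\underline w$ is convex, $\underline w\le\varphi$, and
$\partial_1\underline w\ge1/2$ in $B_5$.

Let $w$ be the supremum of all admissible functions $z$ on $\R^n$ such
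that $\underline w\le z\le\varphi$ and $z$ is non-decreasing in $x_1$
within $B_5$. This family is locally equicontinuous by \eqref{eq:holder},
so $w$ belongs to it. Moreover $w=P$ outside $B_3$.

For $|y|\le1$ and $C_\delta$ large, the function
$w^y=\frac12(w(\cdot+y)+w(\cdot-y))-C_\delta|y|^2$ is admissible, lies
below $\varphi$ and is non-decreasing in $x_1$ within $B_4$. Since
$\max(w,w^y)=w$ outside $B_3$, this maximum belongs to the family. Hence
$w^y\le w$, that is, $w$ is semi-concave. By Lemma~\ref{lem:cone}(b), it
follows that $w\in C^{1,1}$, with $D^2w\in\Cc$ a.e.

Next, $(w-x_1)(x_0)$ lies between $-11m/4$ and $-m$, and $w-x_1\le m/2$ in
$B_2$. By \eqref{eq:holder}, $w-x_1\le-m+4m|x-x_0|^\beta$ in $B_1(x_0)$.
As $P-x_1\ge-m/2$, we obtain
\begin{equation}\label{eq:vol}
|\{w<P\}|\ge c>0 .
\end{equation}

\smallskip\emph{Step 4: contact points.} Let $x\in\{w<P\}$ be a point at
which $w$ has a second order Taylor polynomial $T$, and suppose that
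$w_1(x)\B(D^2w(x))>0$. Then $w_1(x)>0$, and $D^2w(x)$ lies in the open set
$\Oo$.

We claim that $w(x)=\varphi(x)$. Otherwise, for $\eta$ small and then
$\rho$ small, the polynomial $T-\eta|\cdot-x|^2+\eta\rho^2/2$ is
admissible, increasing in $x_1$ and below $\varphi$ in $B_\rho(x)$. It is
below $w$ on $\partial B_\rho(x)$ and above $w$ at $x$. Taking its maximum
with $w$ in $B_\rho(x)$ contradicts the definition of $w$.

Thus $w$ touches $v^\delta$ from below at $x$. By \eqref{eq:jets} and
Lemma~\ref{lem:cone}(c), $c|D^2w|\le(1+w_1)^{-\gamma}f^\delta$ at this
point. Since $\gamma s\ge1$,
$$
w_1\B(D^2w)\le Cw_1(1+w_1)^{-\gamma s}(f^\delta)^s\le C(f^\delta)^s .
$$
We now apply Lemma~\ref{lem:int} with $L=1$, $\eps=m/2$ and $R=4$. The two
integrands agree a.e.\ on $\{w=P\}$. Using \eqref{eq:vol}, we find
$$
c\,m^s\le\int_{\{w<P\}}P_1\B(\eps I)\le\int_{\{w<P\}}w_1\B(D^2w)
\le C\int_{B_1}(f^\delta)^s .
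$$
Letting $\delta\to0$ ends the proof.
\end{proof}

\section{Calder\'on-Zygmund estimate}\label{sec:cz}

\begin{thm}[Calder\'on-Zygmund estimate]\label{thm:cz}
Let $\gamma>0$ and $q_\gamma<q<\infty$, and let $F$ satisfy {\rm(A)}. If
$f\in C(B_1)\cap L^q(B_1)$ and $u$ is a bounded solution of
\eqref{eq:main}, then
\begin{equation}\label{eq:cz}
\big\||Du|^\gamma Du\big\|_{W^{1,q}(B_{1/2})}\le
C\big(\|u\|_{L^\infty(B_1)}^{1+\gamma}+\|f\|_{L^q(B_1)}\big),
\end{equation}
where $C$ depends only on $n,\lambda,\Lambda,\gamma$ and $q$.
\end{thm}

\begin{rem}
The continuity of $f$ only gives a meaning to the equation. Neither its
modulus of continuity nor its supremum enters the constant.
\end{rem}

Sobolev's and Morrey's embeddings, together with \eqref{eq:Phi}, give the
following consequence.

\begin{cor}
Under the same assumptions, the quantity
$\|u\|_{L^\infty(B_1)}+\|f\|_{L^q(B_1)}^{1/(1+\gamma)}$ controls $Du$ in
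$C^{0,\frac{q-n}{q(1+\gamma)}}(B_{1/2})$ if $q>n$. If $q<n$, it controls
$Du$ in $L^{\frac{(1+\gamma)nq}{n-q}}(B_{1/2})$ and $u$ in
$C^{0,1-\frac{n-q}{q(1+\gamma)}}(B_{1/2})$.
\end{cor}

\section{Optimality of the exponent}\label{sec:sharp}

\begin{prop}\label{prop:sharp}
Assume that $q_P=q_j$ for some $j$, which is the case if
$\Lambda\ge(n-1)\lambda$. Then, for every $\gamma>0$, the estimate of
Corollary~\ref{cor:abp} is false for $1\le s<q_P$, and \eqref{eq:cz} is
false for $q=q_P$ and $F=\Mm$.
\end{prop}

\begin{proof}
We use a laminate, in the spirit of \cite{cfm,bsv}. Let $\theta=\theta_j$
and $\omega=1/\theta-1$. Consider $n$ independent Markov chains
$\eta_i(t)$ on $\{1,-\omega\}$, starting from $1$. They jump from $1$ at
rate $\theta$ and from $-\omega$ at rate $1-\theta$, so that each
$e^t\eta_i(t)$ is a martingale. Let $N_t$ be the number of negative
entries, and let $\tau$ be the first time at which $N_t=j$.

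By \eqref{eq:rec}, $e^{q_jt}\Kr_{N_t}(q_j;\theta)$ is a martingale up to
time $\tau$. As $\Kr_i(q_j;\theta)$ is positive for $i<j$ and vanishes for
$i=j$, we get $\mathbb P(\tau>t)\simeq e^{-q_jt}$. Given $T>0$, let $X$ be
the matrix $e^t\,\mathrm{diag}(\eta_i(t))$ at time $t=\min(\tau,T)$. If
$\tau\le T$, then $\Mm(X)=0$ by the choice of $\theta_j$. Therefore
\begin{equation}\label{eq:lam}
\mathbb E\,|\Mm(X)|^s\le Ce^{(s-q_j)T},\qquad
\mathbb E\,|X|^{q_j}\ge c\int_0^Te^{q_jt}\,\mathbb P(\tau>t)\,dt\ge cT .
\end{equation}
These bounds persist if the chains are observed only on a fine grid of
times, and stopped as soon as $N_t\ge j$ is observed. Updating one entry
at a time, we then obtain $X$ from $I$ by finitely many splittings. Each
of them replaces one diagonal entry by two values with the same mean.

Such a splitting is realized by Hessians as follows. On an open set where
the Hessian is constant, add $\eps^2\zeta(x)g(x_i/\eps)$. Here $\zeta$ is
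a cut-off function, and $g$ is smooth and periodic, with $g''$ equal to
the two required increments except on a small set. The perturbation is
small in $C^1$. The Hessian remains bounded, and it takes the two
prescribed values, in nearly the prescribed proportions, on open sets of
nearly full measure. Iterating this in a ball $B$, we get a smooth
function $z$, equal to $|x|^2/2$ outside $B$ and arbitrarily $C^1$-close
to it, such that the averages of $|\Mm(D^2z)|^s$ and $|D^2z|^{q_j}$ on $B$
obey \eqref{eq:lam}, with other constants.

Take $B=B_1$, $u=z-1/2$ and $f=2^\gamma|\Mm(D^2z)|$. Then $u=0$ on
$\partial B_1$ and $u(0)\le-1/4$, while $\|f\|_{L^s}\to0$ as $T\to\infty$
if $s<q_j$. This proves the first claim. Now take $B=B_{1/2}$, $s=q_j$ and
$u=3x_1+z$, so that $1\le|Du|\le5$ in $B_1$. As $T\to\infty$, the
right-hand side of \eqref{eq:cz} with $q=q_j$ stays bounded, and the
left-hand side tends to infinity.
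\end{proof}

\section{Proof of the Calder\'on-Zygmund estimate}\label{sec:proofs}

Changing $u$ into $-u$ if necessary, we assume that $F$ is concave. We fix
$s\in(q_\gamma,q)$. A \emph{solution in $B_4$} means a solution of
\eqref{eq:main} near $\overline B_4$, for some concave $F$ satisfying (A).
We shall study sequences of such solutions $u_j$, with data $F_j$ and
$f_j$, for which
\begin{equation}\label{eq:seq}
\sup_j\,[DV_j]_{s,B_4}\le A<\infty,\qquad [f_j]_{s,B_4}\to0 .
\end{equation}
Steps 1 to 5 show that $DV_j$ converges strongly along a subsequence.
Step~6 derives the theorem from this fact.

\paragraph{Step 1.} We normalize the sequence. Define $p_j$ by
$\Phi(p_j)=(V_j)_{B_4}$, and put
$$
a_j=(1+|p_j|)^\gamma,\qquad b_j=\frac{p_j}{1+|p_j|},\qquad
\eta_j=(1+|p_j|)^{-1-\gamma}.
$$
Let $v_j=a_j(u_j-p_j\cdot x-c_j)$, where $c_j$ is chosen so that $v_j$ has
mean zero. Let $\widetilde F_j(X)=a_jF_j(X/a_j)$ and
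$\xi_j=b_j+\eta_jDv_j=Du_j/(1+|p_j|)$. Almost everywhere on
$\{\xi_j\ne0\}$,
\begin{equation}\label{eq:norm}
|\xi_j|^\gamma\widetilde F_j(D^2v_j)=f_j,\qquad DV_j=D\Phi(\xi_j)D^2v_j .
\end{equation}
By \eqref{eq:Phi}, $|Dv_j|\le C(1+|V_j-\Phi(p_j)|)$. Since $s>n/2$,
Sobolev's inequality bounds $v_j$ in $W^{1,r}(B_4)$ by $C(1+A)$, for some
$r>n$.

Along a subsequence, $v_j\to h$ uniformly, $V_j-\Phi(p_j)$ converges in
$L^1$ and a.e., $b_j\to b$, $\eta_j\to\eta$, and
$\widetilde F_j\to F_\infty$ locally uniformly. Either $\eta>0$, or
$\eta=0$ and $|b|=1$. In both cases, the identity
$$
\Phi(b_j+\eta_jDv_j)-\Phi(b_j)=\eta_j\big(V_j-\Phi(p_j)\big)
$$
shows that $Dv_j$ converges a.e. Hence $Dv_j\to Dh$ in $L^1$. If $\eta>0$,
then $p_j$ converges, $u_j-c_j$ tends uniformly to some $u_\infty$, and
$V_j\to\Phi(Du_\infty)$ in $L^1$.

\paragraph{Step 2.} We show that $F_\infty(D^2h)=0$. This is where
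Theorem~\ref{thm:abp} is used. Let a quadratic polynomial $\varphi$ touch
$h$ strictly from below at $x_0$, with $b+\eta D\varphi(x_0)\ne0$. Suppose
that $F_\infty(D^2\varphi)>0$. Put
$$
\varphi_j=p_j\cdot x+c_j+\varphi/a_j,\qquad \bar p_j=D\varphi_j(x_0).
$$
Then $|\bar p_j|/(1+|p_j|)$ has a positive limit. For a small fixed $\rho$
and large $j$, we have $|D\varphi_j-\bar p_j|\le|\bar p_j|/4$ in
$B_\rho(x_0)$, and $F_j(D^2\varphi_j)\ge0$.

Consider $\tilde u_j=u_j-\varphi_j+\bar p_j\cdot(x-x_0)$ in this ball. A
subjet $(p,X)$ of $\tilde u_j$ with $|p|\ge|\bar p_j|/2$ yields a subjet
$(p',X+D^2\varphi_j)$ of $u_j$ with $|p'|\ge|p|/2$. Since
$\Mm(X)\le F_j(X+D^2\varphi_j)$, condition \eqref{eq:large} holds for
$\tilde u_j$, with $p_0=\bar p_j$ and right-hand side $2^\gamma|f_j|$.

There is $\mu>0$ such that, for large $j$, $v_j-\varphi\ge2\mu$ on
$\partial B_\rho(x_0)$ and $(v_j-\varphi)(x_0)\le\mu$. We apply
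Theorem~\ref{thm:abp} to $\tilde u_j-2\mu/a_j$ and multiply by $a_j$:
$$
\min\{\mu,\ a_j|\bar p_j|\rho\}\le
C_\rho\,a_j|\bar p_j|^{-\gamma}\|f_j\|_{L^s}.
$$
The left-hand side is bounded below and the right-hand side tends to zero,
a contradiction.

Concavity was not used, so the same argument applies to $-u_j$. Thus
$|b+\eta Dh|^\gamma F_\infty(D^2h)=0$ in the viscosity sense. This gives
$F_\infty(D^2h)=0$, directly if $\eta=0$ and by (R3) if $\eta>0$. We set
$$
\xi=b+\eta Dh,\qquad H=D\Phi(\xi)D^2h .
$$
By (R1), $H$ is H\"older continuous in $B_2$, with a universal exponent
and a norm bounded in terms of $A$. If $\eta>0$, then $\xi$ is a positive
multiple of $Du_\infty$, $H=D\Phi(Du_\infty)D^2u_\infty$, and $u_\infty$
solves a homogeneous equation satisfying (A).

\paragraph{Step 3.} We prove that
\begin{equation}\label{eq:nondeg}
DV_j\to H\quad\text{in }L^1(B_1\cap\{\xi\ne0\}).
\end{equation}
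Let $x_0$ lie in a compact set $S\subset\overline B_1\cap\{\xi\ne0\}$, and
let $\tau=|\xi(x_0)|/4$. Take $\rho$ small, uniformly for $x_0\in S$, so
that $|Dh-Dh(x_0)|\le\tau/2$ in $B=B_\rho(x_0)$. Let $T:\R^n\to\R^n$ be
smooth, equal to the identity on $B_\tau(Dh(x_0))$, and supported in
$B_{2\tau}(Dh(x_0))$. Put $W_j=T(Dv_j)$ and $U_j=W_j-Dh$.

For large $j$, we have $|\xi_j|\ge\tau$ wherever $Dv_j$ lies in the
support of $T$. By \eqref{eq:norm}, $W_j$ is therefore bounded in
$W^{1,s}(B)$. Moreover, $W_j=Dv_j$ outside a set $E_j$ with $|E_j|\to0$.
It follows that $U_j\to0$ in $L^1(B)$ and weakly in $W^{1,s}(B)$, and that
$\mathrm{curl}\,U_j\to0$ in $L^1(B)$.

Let $X_0=D^2h(x_0)$ and let $A_j$ be a supergradient of $\widetilde F_j$
at $X_0$. Along a subsequence, $A_j\to A_0$, with
$\lambda I\le A_0\le\Lambda I$. Almost everywhere in $B\setminus E_j$,
$$
\tr A_j(DW_j-X_0)\ge\widetilde F_j(D^2v_j)-\widetilde F_j(X_0)
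\ge-\tau^{-\gamma}|f_j|-o(1).
$$
Hence the negative part of $\tr A_0(DW_j-X_0)$ tends to zero in $L^1(B)$.
The integral of this function tends to $\int_B\tr A_0(D^2h-X_0)$, and
$|D^2h-X_0|\le C_A\rho^\alpha$ in $B$. Thus
$$
\limsup_j\int_B|\tr(A_0DU_j)|\le C_A\rho^\alpha|B| .
$$

For a compactly supported field $U$, the identity
$$
(A_0)_{ab}\partial_{ab}U^i=\partial_i\tr(A_0DU)
+(A_0)_{ab}\partial_a(\partial_bU^i-\partial_iU^b)
$$
expresses $DU$ through singular integrals of $\tr(A_0DU)$ and
$\mathrm{curl}\,U$. We apply the weak $(1,1)$ estimate and Kolmogorov's
inequality to $U_j$ times a cut-off function. The terms containing the
gradient of the cut-off tend to zero in $L^1$, so
$$
\limsup_j\int_{B_{\rho/2}(x_0)}|DU_j|^{1/2}\le C_A\rho^{\alpha/2}|B| .
$$
The constant does not depend on the subsequence, so the bound holds for
the whole sequence. We cover $S$ by $O(\rho^{-n})$ such balls and let
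$\rho\to0$. This shows that $D^2v_j\to D^2h$, and hence $DV_j\to H$, in
measure on $S$. Since $DV_j$ is bounded in $L^s$ with $s>1$,
\eqref{eq:nondeg} follows.

\paragraph{Step 4.} To treat the set $\{\xi=0\}$, we need a dichotomy.

\begin{lem}\label{lem:dich}
There are universal constants $\theta\in(0,1/8]$ and $C_1$ with the
following property. For each $A$ there is $\delta(A)>0$ such that every
solution in $B_4$ with
$$
[V]_{1,B_4}\le1,\qquad [DV]_{s,B_4}\le A,\qquad [f]_{s,B_4}\le\delta(A)
$$
satisfies $[V]_{1,B_{4\theta}}\le\theta$ or $[DV]_{1,B_{4\theta}}\le C_1$.
\end{lem}

\begin{proof}
Consider a sequence satisfying \eqref{eq:seq} and $[V_j]_{1,B_4}\le1$.
Then $\eta>0$ and $[Du_\infty]_{1,B_4}\le1$. By Poincar\'e's inequality
and (R1), $|Du_\infty|+|D^2u_\infty|\le C_2$ in $B_1$, where $C_2$ does
not depend on $A$. Fix $\theta\le1/8$ with
$(12C_2\theta)^{1+\gamma}\le\theta/2$, and let
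$C_1=(1+\gamma)C_2^{1+\gamma}+1$.

If $|Du_\infty(0)|\le8C_2\theta$, then $|\Phi(Du_\infty)|\le\theta/2$ in
$B_{4\theta}$, and the first alternative holds for large $j$. Otherwise
$Du_\infty$ does not vanish in $B_{4\theta}$, and the second one holds for
large $j$ by \eqref{eq:nondeg}. So there is no sequence of
counterexamples with $\delta\to0$.
\end{proof}

\paragraph{Step 5.} We return to a sequence satisfying \eqref{eq:seq} and
show that
\begin{equation}\label{eq:strong}
DV_j\to H\quad\text{in }L^1(B_1).
\end{equation}
Let $Z=B_1\cap\{\xi=0\}$. Since $H=0$ on $Z$, it remains to prove that
$\int_Z|DV_j|\to0$. We may assume that $\eta>0$, as $Z$ is empty
otherwise.

Fix $\tau>0$ and $A'>0$. For $x\in Z$, we have
$|\Phi(Du_\infty)|\le C_Ar^{1+\gamma}$ in $B_{4r}(x)$. Hence there is
$r\le1/4$ such that, for all large $j$ and all $x\in Z$,
\begin{equation}\label{eq:small}
[V_j]_{1,B_{4r}(x)}\le\tau r .
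\end{equation}
Extend $DV_j$ and $f_j$ by zero outside $B_4$, and let
$$
S_j=\{x\in Z:\ M_s(DV_j)(x)\le A'\tau,\ \ M_sf_j(x)\le\delta(A')\tau\}.
$$
By the maximal theorem, $|Z\setminus S_j|\le C_A(A'\tau)^{-s}+o(1)$.

Let $x\in S_j$ with $V_j(x)\ne0$. We rescale $B_{4r}(x)$ to $B_4$ so that
$V_j$ is divided by $\tau r$, and apply Lemma~\ref{lem:dich}. Either
\eqref{eq:small} holds with $\theta r$ in place of $r$, or the mean of
$|DV_j|$ on $B_{4\theta r}(x)$ is at most $C_1\tau$. In the first case we
repeat the argument. This must stop, since $V_j$ is continuous and
$V_j(x)\ne0$.

So each such $x$ is the center of a ball, contained in $B_2$, on which the
mean of $|DV_j|$ is at most $C_1\tau$. Besicovitch's covering theorem and
Lemma~\ref{lem:qual} give $\int_{S_j}|DV_j|\le C\tau$. By H\"older's
inequality on $Z\setminus S_j$,
$$
\limsup_j\int_Z|DV_j|\le C\tau+C_A(A'\tau)^{1-s}.
$$
We let $A'\to\infty$ and then $\tau\to0$. This proves \eqref{eq:strong}.

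\paragraph{Step 6.} We claim that for every $\eps>0$ there are
$\vartheta\in(0,1)$ and $C_\eps$ such that every solution near
$\overline B_{4r}(x)$ satisfies
\begin{align}
\big[DV-(DV)_{B_{\vartheta r}(x)}\big]_{1,B_{\vartheta r}(x)}
&\le\eps[DV]_{s,B_{4r}(x)}+C_\eps[f]_{s,B_{4r}(x)},\label{eq:P1}\\
[DV]_{1,B_r(x)}&\le\eps[DV]_{s,B_{4r}(x)}+C_\eps[f]_{s,B_{4r}(x)}
+C_\eps\frac{(\osc_{B_{4r}(x)}u)^{1+\gamma}}{r^{2+\gamma}}.\label{eq:P2}
\end{align}
Choose $\vartheta$ such that the oscillation on $B_\vartheta$ of every
limit $H$ obtained with $A=1$ is at most $\eps/2$.

If \eqref{eq:P1} failed for every $C_\eps$, we could rescale the
counterexamples so that $x=0$, $r=1$ and $[DV_j]_{s,B_4}=1$. The left-hand
sides would be bounded and larger than $\eps$, and we would have
$[f_j]_{s,B_4}\to0$. This contradicts \eqref{eq:strong}.

If \eqref{eq:P2} failed, we would have in addition $\osc_{B_4}u_j\to0$.
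Since $v_j$ is bounded, $p_j$ would be bounded. Then $u_\infty$ would be
constant and $H=0$, which again contradicts \eqref{eq:strong}.

Now let $u$ be as in Theorem~\ref{thm:cz}, and let $1/2\le r<R\le3/4$.
Cover $B_r$ by disjoint cubes $Q$ of side $c\vartheta(R-r)$, each meeting
$B_r$, with $c=c(n)$ small. Let $g^\#(x)$ be the supremum of the mean
oscillations of $g$ over the subcubes of $Q$ containing $x$. The local
Fefferman-Stein inequality \cite{iw} reads
$$
\|g\|_{L^q(Q)}\le C\|g^\#\|_{L^q(Q)}+C|Q|^{1/q}[g]_{1,Q}.
$$
By \eqref{eq:P1} and \eqref{eq:P2}, at every point of $Q$,
$$
(DV)^\#+[DV]_{1,Q}\le C\eps M_s(1_{B_R}DV)+C_\eps M_s(1_{B_R}f)
+C_\eps\frac{\|u\|_{L^\infty}^{1+\gamma}}{(R-r)^{2+\gamma}} .
$$
We sum the $q$-th powers over the cubes and use that $M_s$ is bounded on
$L^q$. For a small universal $\eps$, we get
$$
\|DV\|_{L^q(B_r)}\le\frac12\|DV\|_{L^q(B_R)}+C\|f\|_{L^q(B_1)}
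+C\frac{\|u\|_{L^\infty}^{1+\gamma}}{(R-r)^{2+\gamma}} .
$$
The norms are finite by Lemma~\ref{lem:qual}. We iterate along radii
$r_i\uparrow3/4$ with $r_0=1/2$ and $r_{i+1}-r_i$ proportional to $\nu^i$,
where $1/2<\nu^{2+\gamma}<1$. This bounds $\|DV\|_{L^q(B_{1/2})}$ by the
right-hand side of \eqref{eq:cz}.

Finally, let $\Phi(p)=(V)_{B_{1/2}}$. Testing $Du$ against a fixed bump
function and using \eqref{eq:Phi}, we find
$$
|p|\le C\|u\|_{L^\infty}+C[V-\Phi(p)]_{1,B_{1/2}}^{1/(1+\gamma)}.
$$
Poincar\'e's inequality then bounds $V$ itself, and Theorem~\ref{thm:cz}
is proved.\qed

\appendix
\section{Additional proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:qual}}

We work in a ball compactly contained in the domain. By (R4), on a
slightly larger ball, the $C^{0,1/(1+\gamma)}$ semi-norm of $Du$ is at
most some $N$, which we take large. If $Du(x)\ne0$, let
$\rho=(|Du(x)|/(4N))^{1+\gamma}$. In $B_{2\rho}(x)$ we have
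$|Du-Du(x)|\le|Du(x)|/2$, so $F(D^2u)=f|Du|^{-\gamma}$ there in the
viscosity sense. For $r>n$, (R2) gives
$$
\big[|Du|^\gamma D^2u\big]_{r,B_\rho(x)}\le
C\frac{|Du(x)|^{1+\gamma}}\rho+C\sup|f|\le C(N^{1+\gamma}+\sup|f|).
$$
By Besicovitch's theorem, $|Du|^\gamma D^2u$ is in $L^r$ on $\{Du\ne0\}$.
Hence the fields $(|V|-\tau)^+V/|V|$ are bounded in $W^{1,r}$. They tend
to $V$ uniformly as $\tau\to0$, and the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:cone}}

We regard $\B$ as a symmetric function of $\kappa\in\R^n$, and write
$\B_s$ and $\Oo_s$ when the exponent varies. Let $\mu=\kappa_k$ and
$\pi_\kappa(t)=\prod_i(1-\kappa_it)$. For $\mu>0$,
\begin{equation}\label{eq:fp}
\B_s(\kappa)=(-1)^{k+1}\,\fp_0^{1/\mu}t^{-s-1}\pi_\kappa(t)\,dt ,
\end{equation}
where the finite part is computed termwise by the rule
$\fp_0^Tt^{a-1}dt=T^a/a$. The integrand vanishes at the upper limit. Thus
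$\B$ is $C^1$ on $\{\mu>0\}$, and it can be differentiated with this limit
frozen.

On $\overline\Gamma_k$ we have $|\kappa_i|\le n\mu$ for $i\ge k$. Hence
$|\B|\le C|\kappa|^{k-1}\mu^{s-k+1}$, and $\B$ is continuous.

\paragraph{Step 1: $\B\le0$ on $\partial\Gamma_k$.} We may assume that
$\mu>0$ and $\sigma_k=0$, and we argue by induction on $k$. If $k=1$, the
inequality between the arithmetic and geometric means gives
$\pi_\kappa\le1$ on $(0,1/\mu)$. Then
$$
\B=\int_0^{1/\mu}t^{-s-1}(\pi_\kappa-1)\,dt-\frac{\mu^s}s<0 .
$$

If $k\ge2$, then $\sigma_1>0$, because $\sigma_1^2=|\kappa|^2+2\sigma_2$.
By Rolle's theorem, $\pi_\kappa'=-\sigma_1\pi_\nu$ for some
$\nu\in\R^{n-1}$. We have
$\sigma_j(\nu)=(j+1)\sigma_{j+1}(\kappa)/\sigma_1(\kappa)$, so
$\nu\in\partial\Gamma_{k-1}$.

The function $\pi'_\kappa/\pi_\kappa$ is negative at $0$ and decreases
between its poles. So $\pi_\nu$ has no root in $[0,1/\kappa_1)$, and its
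positive roots interlace with those of $\pi_\kappa$. In particular
$\nu_{k-1}\ge\mu$, and $\pi_\nu$ has the sign $(-1)^{k-1}$ on
$(1/\nu_{k-1},1/\mu)$. Integrating by parts in \eqref{eq:fp}, we obtain
$$
\B_s(\kappa)=\frac{\sigma_1}s(-1)^k\,\fp_0^{1/\mu}t^{-s}\pi_\nu\,dt
\le\frac{\sigma_1}s\B_{s-1}(\nu)\le0 .
$$

\paragraph{Step 2: increasing an entry preserves $\Oo$.} Let
$(\kappa',y)\in\Oo$, with $\kappa'\in\R^{n-1}$ in decreasing order, and
put $\kappa_0'=+\infty$. The function $\phi(y)=\B(\kappa',y)$ is defined
on a half-line $[y_0,\infty)$, and $\phi(y_0)\le0$ by Step~1. For $y>y_0$,
$$
\phi'(y)=(-1)^k\,\fp_0^{1/\mu(y)}t^{-s}\pi_{\kappa'}(t)\,dt ,
$$
where $\mu(y)$ is the projection of $y$ on $[\kappa'_k,\kappa'_{k-1}]$.
Outside this interval $\phi'$ is locally constant. Inside it,
$$
\phi''(y)=(-1)^{k-1}y^{s-2}\pi_{\kappa'}(1/y)\ge0,
$$
since exactly $k-1$ factors of $\pi_{\kappa'}(1/y)$ are negative. So
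$\phi$ is convex, and $\phi'>0$ wherever $\phi>0$.

This proves the claim, and shows that the partial derivatives of $\B$ are
positive on $\Oo$. If $k\ge2$, then $\phi'(y)=\B_{s-1}(\kappa')$ for large
$y$. Hence deleting an entry maps $\Oo_s$ into $\Oo_{s-1}$.

\paragraph{Step 3: averaging entries preserves $\Oo$.} Let
$\kappa=(y,z,\kappa'')\in\Oo$ with $y>z$. Then
$$
(\partial_z-\partial_y)\B=(y-z)J(\mu),\qquad
J(a)=(-1)^{k+1}\,\fp_0^{1/a}t^{1-s}\pi_{\kappa''}(t)\,dt .
$$
We show that $J(\mu)>0$. For $k=1$, this is a convergent integral of a
positive function. For $k\ge2$, let $\tilde\mu$ be the $(k-1)$-th largest
entry of $(z,\kappa'')$. By Step~2,
$$
J(\tilde\mu)=\partial_z\B_{s-1}(z,\kappa'')>0 .
$$
If $y\ge\kappa_{k-1}$, then $\tilde\mu=\mu$. Otherwise
$\tilde\mu=\kappa_{k-1}\ge\mu$, and $\pi_{\kappa''}$ has exactly $k-1$
negative factors on $(1/\tilde\mu,1/\mu)$. In that case
$J(\mu)\ge J(\tilde\mu)$.

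Therefore $\B$ increases when two entries move towards their mean, and the
vector stays in the convex set $\Gamma_k$. Repeating this and passing to
the limit, we may replace any group of entries by their mean without
leaving $\Oo$.

\paragraph{Step 4: conclusion.} For $\omega>0$ and $\theta=1/(1+\omega)$,
let $Y_i$ be the vector with $i$ entries equal to $-\omega$ and $n-i$
entries equal to $1$. Then
$$
\pi_{Y_i}(t)=\sum_{l=0}^i\binom il\theta^{-l}t^l(1-t)^{n-l}.
$$
Euler's Beta integral, continued analytically, gives for $i\le n-k$
$$
\B(Y_i)=\B(I)\,\Kr_i(s;\theta),\qquad
\B(I)=\frac{n!}{\prod_{l=0}^n|l-s|}>0 .
$$
Together with Steps~1 and~2 and homogeneity, this completes the proof of
(a).

Let $\kappa\in\Oo$ and $1\le j\le n-1$. Let $b>0$ be the mean of its $n-j$
largest entries, and $-y$ the mean of the other $j$. Suppose that
$y\ge\omega b$. By Steps~3 and~2, $Y_j\in\Oo$, which forces $j\le n-k$.
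By Step~2 again, $Y_i\in\Oo$ for all $i\le j$. Then \eqref{eq:sturm} gives
$s<z_j(\theta)$. We have shown that
\begin{equation}\label{eq:key}
s\ge z_j\Big(\frac1{1+\omega}\Big)\quad\Rightarrow\quad y<\omega b .
\end{equation}
For $j=1$ and $\omega=(n-s)/s$, this is equivalent to the strict form of
the inequality in (b).

Now let $s>q_P$ and $\omega_j=1/\theta_j-1=(n-j)\lambda/(j\Lambda)$. Since
$z_j$ is continuous, \eqref{eq:key} applies with some $\omega<\omega_j$.
Hence
$$
\lambda(n-j)b-\Lambda jy\ge\Lambda j(\omega_j-\omega)b\ge c\,\tr X .
$$
By \eqref{eq:pucci}, $\Mm(X)\ge c\,\tr X$ on $\Oo$. As $\kappa_n$ and
$\Mm$ are concave functions of $X$, both inequalities extend to $\Cc$.
This proves (b) and (c).\qed

\end{document}
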